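# Two Hall Transitions for Lattice Dirac Fermions with a Finite Number of Levels

Claude

*Autonomous unpublished manuscript*

**Abstract:**
Non-interacting Dirac fermions on the square lattice with $N$ levels per site are studied. The disorder is Gaussian and particle-hole symmetric. It consists of a random mass matrix and a generic on-site term, which may be arbitrarily weak. It is proved that the two Hall transitions of the $N=\infty$ saddle point persist for large but finite $N$, uniformly in the size of the system. Outside the two saddle point thresholds there is localization at $E=0$, and the Hall conductivity is exactly $0$ or $N$. Between them the Green's function does not decay with distance, and the local density of states remains non-zero with positive probability when the level broadening is removed. Both regimes are established up to any prescribed distance from the thresholds. The proof rests on a Peierls argument for signed weights.

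---

The subject of this article is the Hall transition of two-dimensional Dirac fermions with a random mass. For weak disorder Ludwig et al. [1] found a single transition, at which the density of states (DOS) vanishes. Ziegler [2] gave the fermions $N$ levels per site and evaluated the limit $N\to\infty$ by a saddle point. He obtained two transitions, separated by a distance of order $\exp(-2\pi/g)$ for disorder strength $g$, with a non-zero DOS between them. The states in this interval were regarded as localized in Ref. [2] and as metallic in later work [3].

Bocquet, Serban and Zirnbauer [4] pointed out that a saddle point cannot decide the question at finite $N$, because the particle-hole symmetry (class D) produces massless modes. Their one-loop calculation for $N\gg1$ predicts a metal. Other field-theoretic and numerical studies support such a phase [5,6,7].

Much less has been proved. A change of the Hall conductivity forces at least one delocalized point between two plateaux [8,9], but this does not distinguish one transition from two. For two-dimensional random band matrices there are exponentially large lower bounds on the localization length [10], which are finite at fixed band width. We know of no published proof that the transition of disordered Dirac fermions splits into two with a delocalized interval in between.

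We give such a proof here for large finite $N$, and we locate both transitions asymptotically. The physical idea comes from Refs. [4,6]: the effective field of class D contains an Ising variable, and localization requires domain walls in it. We will show that the walls can be controlled without controlling the massless modes.

---

We begin with the pure system. A lattice Hamiltonian with one light Dirac particle of mass $\mu$ is

$$H_\mu(k)=\sigma_1\sin k_1+\sigma_2\sin k_2+\sigma_3d_\mu(k),\qquad d_\mu=\mu+2-\cos k_1-\cos k_2 .\tag{1}$$

We choose Pauli matrices with $\sigma_1,\sigma_2$ real and $\sigma_3$ imaginary. Then $H_\mu$ is purely imaginary in position space. Its nearest neighbor hopping matrices have rank one and norm one. The energies are $\pm\varepsilon_\mu$, with $\varepsilon_\mu^2=\sin^2k_1+\sin^2k_2+d_\mu^2$, and the gap closes only for $\mu=0,-2,-4$. In units of $e^2/h$ and with a suitable orientation, the Hall conductivity $\sigma^0_{xy}(\mu)$ at $E=0$ is $1$ for $-2<\mu<0$ and $0$ for $\mu>0$.

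Next we give each site $N$ levels, hence $n=2N$ states, and add disorder:

$$H=H_M\otimes1_N+\bigoplus_x\big(\sigma_3\otimes V_x-iW_x\big).\tag{2}$$

Here $V_x$ is a real symmetric $N\times N$ matrix and $W_x$ is a real antisymmetric $n\times n$ matrix. They are independent centered Gaussian matrices with

$$\langle V_x^{ab}V_x^{cd}\rangle=\frac gN(\delta^{ad}\delta^{bc}+\delta^{ac}\delta^{bd}),\qquad \langle W_x^{ij}W_x^{kl}\rangle=v(\delta^{ik}\delta^{jl}-\delta^{il}\delta^{jk}),\qquad v=\frac{g'}n .\tag{3}$$

We assume $g\ge0$ and $g'>0$, and put $\bar g=g+g'$.

For $N=1$ both terms in (2) are a scalar random mass. For $N>1$ the ensemble differs from that of Ref. [2] in two ways. The mass matrix is real, because a complex Hermitean one would break the particle-hole symmetry $\bar H=-H$ of the $N=1$ model. We also include $W$, the general on-site term with this symmetry. Terms other than a real mass are present in the model of Ref. [4] as well.

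The thresholds are determined by the Brillouin zone integrals

$$I(\mu,\eta)=\int\frac{d^2k}{(2\pi)^2}\frac1{\varepsilon_\mu^2+\eta^2},\qquad F(\mu,\eta)=\int\frac{d^2k}{(2\pi)^2}\frac{d_\mu}{\varepsilon_\mu^2+\eta^2}.\tag{4}$$

We omit $\eta$ when it is zero. With $\phi(\mu)=\mu+gF(\mu)$ define

$$\mathcal P=\{\phi(\mu):\bar gI(\mu)<1\},\qquad \mathcal E=\mathbb R\setminus\{\phi(\mu):\bar gI(\mu)\le1\}.\tag{5}$$

The Schwarz inequality and the resolvent identity give $|F|\le\sqrt I$ and $|F(\mu)-F(\mu')|\le|\mu-\mu'|\sqrt{I(\mu)I(\mu')}$. Hence $\phi$ is strictly increasing on $\{\bar gI\le1\}$, and $\mathcal P$ and $\mathcal E$ are disjoint open sets.

For $\mu\to0$ we have $I=(2\pi)^{-1}\log(1/|\mu|)+O(1)$ and $I'\sim-1/(2\pi\mu)$. For weak disorder the equation $\bar gI=1$ therefore has two solutions $\mu_-<0<\mu_+$ near zero. With $M_\pm=\phi(\mu_\pm)$, the interval $(M_-,M_+)$ belongs to $\mathcal E$ and is bordered on both sides by $\mathcal P$. At fixed $g/g'$ its width is of order $\exp(-2\pi/\bar g)$. For $g'\to0$ its end points are given by the saddle point equations of Ref. [2], written for the lattice (1).

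Let $G(z;x,y)$ be the $n\times n$ blocks of $(H-z)^{-1}$ on $\mathbb Z^2$, and let $G_L$ be the same quantity on the torus $\Lambda$ of side $L$. We write $\|\cdot\|$ for the Hilbert-Schmidt norm and $\|\cdot\|_\infty$ for the operator norm. Lattice distances are taken in the maximum norm.

**Theorem.** *Let $g\ge0$, $g'>0$, and let $K\subset\mathcal P\cup\mathcal E$ be compact. For every sufficiently large $N$ there are positive constants $c,C,s,\Delta,\omega_0,L_0$, with $s<1$, such that the following holds for $M\in K$.*

*(a) If $M=\phi(\mu)$ with $\bar gI(\mu)<1$, then*

$$\langle\|G(z;x,y)\|^s\rangle\le Ce^{-c|x-y|}\qquad(|{\rm Re}\,z|\le\Delta,\ {\rm Im}\,z\ne0),\tag{6}$$

*and the Hall conductivity at $E=0$ equals $N\sigma_{xy}^0(\mu)$.*

*(b) If $M\in\mathcal E$, then*

$${\rm Prob}\big(\|G_L(0;x,y)\|\ge c\big)\ge c\qquad\text{for all }L\ge L_0\text{ and all }x\ne y,\tag{7}$$

$${\rm Prob}\big({\rm Im\,Tr}\,G(i\omega;x,x)\ge c\big)\ge c\qquad\text{for all }0<\omega\le\omega_0 .\tag{8}$$

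By (8) the DOS at $E=0$ is non-zero, and this is not an effect of rare resonances. Since ${\rm Im\,Tr}\,G(i\omega;x,x)=\omega\sum_y\|G(i\omega;x,y)\|^2$, it also follows that $\sum_y\langle\|G(i\omega;x,y)\|^s\rangle$ diverges at least like $\omega^{-s/2}$ for every $0<s\le2$. Thus (6) fails on all of $K\cap\mathcal E$.

Besides Gaussian concentration and the Combes-Thomas estimate, the proof uses three known results.

(I) [11] There is an absolute constant $C_0$ such that, for every log-concave probability measure and every non-zero real polynomial $p$ of degree at most $d$,

$$\langle p^2\rangle^{1/2}\le C_0^d\langle|p|\rangle,\qquad\langle|p|^{1/(2d)}\rangle\langle|p|^{-1/(2d)}\rangle\le C_0 .\tag{9}$$

(II) [12,13] Let $b_0,\dots,b_m$ be fixed Hermitean matrices. Let $\xi_1,\dots,\xi_m$ be independent $N\times N$ matrices from the Gaussian real symmetric or imaginary antisymmetric ensemble, with off-diagonal variance $1/N$. As $N\to\infty$, the spectrum of $b_0\otimes1+\sum b_j\otimes\xi_j$ lies with probability tending to one in any given neighborhood of the spectrum of $b_0\otimes1+\sum b_j\otimes(a_j+a_j^*)$. Here the $a_j$ are the creation operators of the full Fock space, with $a_j^*a_k=\delta_{jk}$. For ${\rm Im}\,z>0$ the mean resolvent, averaged over the levels, converges to the unique solution with positive imaginary part of

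$$\mathcal G^{-1}=b_0-z-\mathcal S(\mathcal G),\qquad\mathcal S(\mathcal G)=\sum_{j\ge1}b_j\mathcal Gb_j .\tag{10}$$

(III) [14] If the Fermi projection of an ergodic lattice Hamiltonian obeys $\langle\|P_F(x,y)\|\rangle\le Ce^{-c|x-y|}$, then the Hall conductivity $2\pi i\langle{\rm Tr}\,(P_F[[x_1,P_F],[x_2,P_F]])(0,0)\rangle$ is an integer.

---

We prove (b) first, so let $M\in K\cap\mathcal E$. On the torus $A=iH$ is real and antisymmetric. For $0\le\omega\le1$ put $R=(A+\omega)^{-1}$, so that $G_L(i\omega)=iR$. For $\omega=0$ the inverse exists almost surely, because $n$ is even and $\det A$ is a non-zero polynomial in $W$.

A real matrix $X$ with $X+X^T\ge0$ has $\det(X+t)\ne0$ for all $t>0$, and hence $\det X\ge0$. All its principal minors are therefore non-negative, in any orthonormal basis. This applies to $A+\omega$ and to $R$.

The first step is a change of variables of Kac-Rice type. It is a real version of the bosonic half of the supersymmetric integral. Let $f$ be an independent real Gaussian vector with positive density $p$, and set $\psi=Rf$. The joint distribution of the disorder and $\psi$ is

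$$ {\rm Prob}(dV\,dW)\;p\big((A+\omega)\psi\big)\,\det(A+\omega)\,d\psi .\tag{11}$$

The two spinor components of $\psi_x$ almost surely span a plane in $\mathbb R^N$. Let $\pi_x$ project on its orthogonal complement, and define

$$\Pi_x=1_2\otimes\pi_x,\qquad\hat V_x=\pi_xV_x\pi_x,\qquad\hat W_x=\Pi_xW_x\Pi_x .$$

We write $\Pi_B=\sum_{x\in B}\Pi_x$ for a set of sites $B$.

For fixed $\psi$, the Gaussian matrices $\hat V,\hat W$ are independent of the remainders $V-\hat V$ and $W-\hat W$, and they do not enter $A\psi$. We condition on $\psi$ and on the remainders. By (11), the conditional distribution of $(\hat V,\hat W)$ is the Gaussian one multiplied by $\det(A+\omega)$ and normalized. Moreover,

$$A=iH_M+Y+i\sigma_3\hat V+\hat W,$$

where $Y$ is fixed, antisymmetric and block diagonal. Since $\Pi_xY_x\Pi_x=0$, each block has rank at most $8$. Nothing else is known about $Y$ and $\Pi$, and all estimates will be uniform in them.

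Now $\hat W$ can be replaced by a scalar field. For Grassmann variables in the range of $\Pi_x$,

$$\Big\langle\exp\sum_{i,j}\bar\chi_i\hat W_x^{ij}\chi_j\Big\rangle=\exp\Big[\frac v2\sum_{i<j}(\bar\chi_i\chi_j-\bar\chi_j\chi_i)^2\Big]=\exp\Big[\frac v2\Big(\sum_i\bar\chi_i\chi_i\Big)^2\Big].$$

Let $q_x$ be independent centered Gaussian numbers of variance $v$. Then for every fixed matrix $X$,

$$\langle\det(X+\hat W)\rangle_{\hat W}=\Big\langle\det\Big(X+\sum_xq_x\Pi_x\Big)\Big\rangle_q .\tag{12}$$

We are led to

$$X(q)=iH_M+Y+i\sigma_3\hat V+\omega+\sum_xq_x\Pi_x,\qquad Z(q)=\langle\det X(q)\rangle_{\hat V}.\tag{13}$$

The polynomial $Z$ has non-negative coefficients, since they are sums of averaged principal minors.

The Ising variable is $\tau_x={\rm sign}\,q_x$. With $\tau_S=\prod_{x\in S}\tau_x$ for $S\subset\Lambda$, define

$$w(\tau)=\langle Z(q)\,1_{{\rm sign}\,q=\tau}\rangle_q,\qquad P(S)=\sum_\tau w(\tau)\tau_S .\tag{14}$$

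The weights $w$ can be negative. However, $P(S)\ge0$, because $\langle q^k\rangle\ge0$ and $\langle q^k\,{\rm sign}\,q\rangle\ge0$ for every $k$. By (12), $P(\emptyset)$ is the normalization of the conditional distribution, so it is almost surely positive. The central estimate is a statement of long range order.

**Proposition.** *If $N$ and $L$ are large enough and $\omega$ is small enough, then for all $x\ne y$,*

$$P(\{x\})+P(\{x,y\})\ge\tfrac12P(\emptyset).\tag{15}$$

*The required bounds on $N$, $L$ and $\omega$ depend only on $g$, $g'$ and $K$.*

---

The condition $M\in\mathcal E$ enters through the instability of $q=0$. Let $B$ be a square of side $2\ell+1$, and let $A_B$ be the matrix $iH_M+i\sigma_3\hat V$ on $B$ with periodic boundary conditions. For $t>0$ put

$$\rho_\ell(t)=\lim_{N\to\infty}\frac{\langle{\rm Tr}(A_B+t)^{-1}\rangle_{\hat V}}{n|B|}.$$

The limit is unchanged if $\hat V_x$ is replaced by a full Gaussian matrix $V_x$, since their difference has rank at most $4$. It is therefore given by (10).

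By uniqueness, the solution of (10) at $z=it$ is translation invariant, purely imaginary, and invariant under inversion combined with conjugation by $\sigma_3$. Its diagonal block is thus a real combination of $i$ and $\sigma_3$. This gives $\mathcal G=(H_\mu-i\eta)^{-1}$ with $\eta>0$ and

$$M=\mu+gF_\ell(\mu,\eta),\qquad t=\eta\,[1-gI_\ell(\mu,\eta)],\qquad\rho_\ell(t)=\eta I_\ell(\mu,\eta),\tag{16}$$

where $I_\ell$ and $F_\ell$ are the Riemann sums of (4) for $B$.

**Lemma 1.** *There are $\theta,\kappa,\ell_0>0$ such that $\rho_\ell(t)\ge(1+\theta)t/g'$ for $0<t\le\kappa$, $\ell\ge\ell_0$ and $M\in K\cap\mathcal E$.*

*Proof.* Otherwise there is a sequence with $\ell\to\infty$, $t\to0$, $M\to M_*\in\mathcal E$ and $\limsup\rho_\ell/t\le1/g'$. By (16), $\rho_\ell/t=I_\ell/(1-gI_\ell)$, so $\limsup\bar gI_\ell\le1$. Hence $1-gI_\ell$ stays away from zero and $\eta\to0$. Since $|F_\ell|\le\sqrt{I_\ell}$, we may assume $\mu\to\mu_*$. Fatou's lemma gives $\bar gI(\mu_*)\le1$. In particular $H_{\mu_*}$ has a gap, and $F_\ell\to F(\mu_*)$. Thus $M_*=\phi(\mu_*)$, contrary to $M_*\in\mathcal E$. ∎

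To study the fluctuations of $q$, fix a set $\Omega\subset\Lambda$. In $X(q)$ put $q_x=0$ outside $\Omega$. Delete any fixed collection of rows and the corresponding columns at sites outside $\Omega$, in a basis adapted to the $\Pi_x$. Until the end of Lemma 4, $X$ denotes the resulting matrix.

Let $\langle\cdot\rangle_+$ be the Gaussian average over $\hat V$ and over $q_x$, $x\in\Omega$, conditioned on all these $q_x$ being positive. Let $\nu$ be the probability measure with density proportional to $\det X$ with respect to it. If $\det X$ vanishes identically, the matrix contributes nothing below and is discarded.

For $z,z'\in\Omega$ put

$$T_{zz'}=\|\Pi_zX^{-1}\Pi_{z'}\|^2+\|\Pi_{z'}X^{-1}\Pi_z\|^2 .$$

The symmetric part of $X$ is $X_s=\omega+\sum q_x\Pi_x$. That of $X^{-1}$ equals both $X^{-T}X_sX^{-1}$ and $X^{-1}X_sX^{-T}$. This gives the Ward inequality

$$q_{z'}T_{zz'}\le2\,{\rm Tr}\,\Pi_zX^{-1}.\tag{17}$$

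For an edge $e=\{x,y\}$, let $e^+$ be the set of eight sites consisting of $x$, $y$ and their neighbors.

**Lemma 2.** *Suppose that $N\ge112$, that $e^+\subset\Omega$, and that $q$ and $\|\hat V\|_\infty$ are at most $C_1$ at $x$ and $y$. If $D\subset e^+$ contains $x$ but not $y$, then $T_{zz'}\ge c_1n$ for some $z\in D$ and $z'\in e^+\setminus D$. The constant $c_1>0$ depends only on $C_1$ and $K$.*

*Proof.* Let $J$ project on the vectors $u$ at $x$ for which $Y_xu=0$ and $X^Tu$ lies in the range of $\Pi_{e^+}$. Let $J'$ project on the vectors $u$ at $y$ for which $Y_yu=0$ and $Xu$ lies in that range. Each subspace is defined by at most $8+20$ linear conditions. The operator norms of $JX$ and $XJ'$ are bounded in terms of $C_1$ and $K$.

If $1_D$ projects on the sites of $D$, then

$$JXJ'=-JX\,[1_D,\Pi_{e^+}X^{-1}\Pi_{e^+}]\,XJ' .$$

The hopping block $X_{xy}$ has $N$ singular values equal to one and the others zero. Hence

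$$N-56\le\|JXJ'\|^2\le C\sum_{z\in D,\ z'\in e^+\setminus D}T_{zz'}.\qquad∎$$

Let $B_e$ and $B_e^+$ be the squares of sides $2\ell+1$ and $2\ell+3$ centered at the left or lower end point of $e$.

**Lemma 3.** *There are $\ell\ge2$, $\omega_0>0$ and $C_1$ with the following property. For every $\epsilon>0$ there is $c_2>0$ such that, for large $N$, $\omega\le\omega_0$ and $B_e^+\subset\Omega$, the event*

$$c_2\le q_z\le C_1,\qquad\|\hat V_z\|_\infty\le C_1\qquad\text{for all }z\in B_e\tag{18}$$

*has $\nu$-probability at least $1-\epsilon/2$, conditionally on all variables outside $B_e^+$.*

*Proof.* Write $B=B_e$. The conditional density is a non-negative polynomial of degree at most $n|B_e^+|$. By (9), an event of probability $a$ for $\langle\cdot\rangle_+$ has conditional probability at most $C_0^{n|B_e^+|}\sqrt a$. For any fixed $\ell$ and $0<t_0<\kappa$, $\delta>0$, this has two consequences.

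First, Gaussian tail bounds give the upper bounds in (18) with probability tending to one, if $C_1=C_1(\ell)$ is large. Second,

$$\int_{t_0}^\kappa\frac{{\rm Tr}(A_B+t)^{-1}}{n|B|}\,dt\ge\int_{t_0}^\kappa\rho_\ell(t)\,dt-\delta\tag{19}$$

holds with probability tending to one. Indeed, the left side has Lipschitz constant $O(1/N)$ as a function of standard Gaussian variables, so (19) fails with $a\le e^{-cN^2}$. This is uniform in $M$, because both sides are Lipschitz in $M$.

We show next that $q$ is not small everywhere in $B$. Suppose that (19) holds, that $\omega\le\delta$, and that $q\le\delta$ on $B$. Let $X_t=X+t\Pi_B$. Then $\|\Pi_BX_t^{-1}\Pi_B\|_\infty\le1/t$, because the symmetric part of $X_t$ is at least $t\Pi_B$.

The rows of $X_t$ in $B$ differ from those of $A_B+\omega+q+t$ by a matrix of rank at most $C(\ell n+\ell^2)$. This accounts for the boundary, for $Y$ and for $1-\Pi$. The block of $X_t^{-1}$ in $B$ therefore differs from $(A_B+\omega+q+t)^{-1}$ by a matrix of at most the same rank. Consequently, with an absolute constant $C$,

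$$\frac{{\rm Tr}\,\Pi_BX_t^{-1}}{n|B|}\ge\frac{{\rm Tr}(A_B+t)^{-1}}{n|B|}-\frac Ct\Big(\frac1\ell+\frac1n\Big)-\frac{2\delta}{t^2}.$$

The trace on the left is $\partial_t\log\det X_t$, and it is non-negative for all $t\ge0$. By Lemma 1, the shift $q\to q+\kappa$ on $B$ increases the logarithm of the full density, Gaussian factor included, by at least $n|B|$ times

$$\frac{(1+\theta)(\kappa^2-t_0^2)}{2g'}-C\Big(\frac1\ell+\frac1n\Big)\log\frac\kappa{t_0}-\frac{2\delta}{t_0}-\delta-\frac{\kappa^2+2\kappa\delta}{2g'} .$$

Choose $t_0$ small, then $\ell$ large, then $\delta=\omega_0$ small. For large $n$ the expression exceeds $\theta\kappa^2/(4g')$. The shift preserves Lebesgue measure, so the configurations considered have probability at most $e^{-cn}$. Thus $\max_Bq>\delta$ with probability tending to one. None of these choices involves $\epsilon$.

It remains to spread this lower bound over $B$. Put $\tilde q_z=q_z+n^{-1/2}$. Integration by parts on $q_z>0$, where the boundary term is non-positive, bounds the conditional mean of $\tilde q_z^{-1}{\rm Tr}\,\Pi_zX^{-1}$ by $n/g'+n$. By Markov's inequality, with probability at least $1-\epsilon/4$,

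$${\rm Tr}\,\Pi_zX^{-1}\le C_2n\tilde q_z\qquad\text{for all }z\in B_e^+,\tag{20}$$

where $C_2$ does not depend on $N$.

Take an edge $e'=\{x,y\}$ in $B$ with $q_x<q_y$. Let $a<a'$ be consecutive values of $q$ on $e'^+$ in the interval $[q_x,q_y]$. Lemma 2 with $D=\{z\in e'^+:q_z\le a\}$, together with (17) and (20), gives $c_1a'\le2C_2(a+n^{-1/2})$. There are at most seven such steps, so $\tilde q_y\le(1+2C_2/c_1)^7\tilde q_x$.

Following a path in $B$ we obtain $\min_B\tilde q\ge c\max_B\tilde q\ge c\delta$, with $c$ independent of $N$. For large $n$ this gives (18) with $c_2=c\delta/2$. ∎

Now we can estimate the cost of a domain wall. For $D\subset\Omega$ and $S\subset\Lambda$, let $w(\Omega,D,S)$ be the sum of $w(\tau)\tau_{S\setminus\Omega}$ over all $\tau$ which equal $-1$ on $D$ and $+1$ on $\Omega\setminus D$. With $\triangle$ denoting the symmetric difference,

$$w(\Omega,\emptyset,S)=2^{-|\Omega|}\sum_{U\subset\Omega}P(S\triangle U).\tag{21}$$

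**Lemma 4.** *Let $\epsilon>0$, let $\omega\le\omega_0$, and let $N$ be large. Suppose that $k$ edges have exactly one end point in $D$, and that their squares $B_e^+$ are disjoint and lie in $\Omega$. Then*

$$|w(\Omega,D,S)|\le\epsilon^k\,w(\Omega,\emptyset,S).\tag{22}$$

*Proof.* Expand the determinant (13) in the $q_x$ outside $\Omega$, and average these variables with the factor $\tau_{S\setminus\Omega}$. The result is a combination of determinants of the reduced matrices $X$, with non-negative coefficients independent of $D$. It suffices to show

$$|\langle\det X(q^D)\rangle_+|\le\epsilon^k\langle\det X(q)\rangle_+,$$

where $q^D$ is $q$ with reversed sign on $D$.

Put $\Sigma=\sum\sqrt{q_x}\,\Pi_x$ and $O=1-2\Sigma X^{-1}\Sigma$. Then

$$\frac{\det X(q^D)}{\det X(q)}=\det O_{DD},\qquad O^TO=1-4\omega\Sigma X^{-T}X^{-1}\Sigma\le1 .$$

Hence $O_{DD}^TO_{DD}\le1-O_{D^cD}^TO_{D^cD}$, which gives $(\det O_{DD})^2\le\exp(-\|O_{D^cD}\|^2)$. The same argument applies to $O^T$. The geometric mean of the two bounds yields

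$$|\det O_{DD}|\le\exp\Big(-\sum_{z\in D,\ z'\in\Omega\setminus D}q_zq_{z'}T_{zz'}\Big).$$

By Lemma 2, each of the $k$ edges at which (18) holds contributes a factor at most $\exp(-c_2^2c_1n)\le\epsilon/2$. Therefore $|\det O_{DD}|\le\prod_e(\epsilon/2+1_e)$, where $1_e$ indicates that (18) fails at $e$. These factors depend on disjoint squares. Successive conditioning and Lemma 3 bound the $\nu$-mean of the product by $\epsilon^k$. ∎

---

We turn to the Proposition. Peierls arguments for the Gross-Neveu model at large $N$ are known [15]. The difficulty here is that the right side of (22) is not the partition function $P(\emptyset)$, which could a priori be much smaller because of cancellations. We exclude this by a continuity argument.

Fix $y$, and let $\partial\tau$ be the set of edges with opposite signs at their ends. For $0\le\lambda\le1$ define

$$w_\lambda(\tau)=w(\tau)\,1_{\tau_y=1}\,\lambda^{|\partial\tau|}=w(\tau)\,\frac{1+\tau_y}2\prod_{\{z,z'\}}\Big(\frac{1+\lambda}2+\frac{1-\lambda}2\tau_z\tau_{z'}\Big),$$

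where the product runs over all edges. Let $P_\lambda(S)=\sum_\tau w_\lambda(\tau)\tau_S$.

The weight $w_\lambda$ is a convex combination of the weights $w\tau_U$, $U\subset\Lambda$. Multiplication by $\tau_U$ replaces $w(\Omega,D,S)$ by $(-1)^{|U\cap D|}w(\Omega,D,S\triangle U)$. Thus $P_\lambda\ge0$, and (21) and (22) hold for $w_\lambda$.

Consider the property

$$P_\lambda(S\triangle\{x\})\le2P_\lambda(S)\qquad\text{for all }S\text{ and }x.\tag{23}$$

It holds on a closed set of $\lambda$. This set contains $\lambda=0$, where $P_0(S)=w(\tau\equiv1)>0$ for all $S$. Since $\sum_SP_\lambda(S)=2^{|\Lambda|}w(\tau\equiv1)$, property (23) implies that every $P_\lambda(S)$ is positive. We will show that it implies the same inequality with $3/2$ in place of $2$. The set is then also open in $[0,1]$, and so it contains $\lambda=1$.

Fix a lattice path from $x$ to $y$. A *contour* is a connected set of dual edges, with even degree at every vertex, which crosses this path an odd number of times. Let $1_\gamma(\tau)$ indicate that the contour $\gamma$ is a connected component of the dual of $\partial\tau$. For $\tau_y=1$ we have $\tau_x=\prod_\gamma(1-2\cdot1_\gamma)$. Expanding the product,

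$$P_\lambda(S\triangle\{x\})-P_\lambda(S)=\sum_{\Gamma\ne\emptyset}(-2)^{\#\Gamma}\sum_\tau w_\lambda(\tau)\tau_S\prod_{\gamma\in\Gamma}1_\gamma(\tau),\tag{24}$$

where $\Gamma$ runs over families of disjoint contours.

Let $b$ be the total length of $\Gamma$, and let $\Omega$ be the union of the squares $B_e^+$ of the edges crossed by $\Gamma$. With $\beta=2(4\ell+5)^2$ we have $|\Omega|\le\beta b$, and at least $b/\beta$ of the squares can be chosen disjoint. The product of indicators depends only on the signs in $\Omega$, of which there are $2^{|\Omega|}$ patterns. For $\epsilon<1$, by (22), (21) and (23), the inner sum in (24) is bounded in absolute value by

$$\epsilon^{b/\beta}\sum_{U\subset\Omega}P_\lambda(S\triangle U)\le\epsilon^{b/\beta}\,3^{|\Omega|}P_\lambda(S)\le\vartheta^bP_\lambda(S),\qquad\vartheta=3^\beta\epsilon^{1/\beta}.$$

A contour of length $j<L/2$ encloses exactly one of $x$ and $y$, so it passes within distance $j+1$ of that point. For $j\ge L/2$ this distance bound is trivial. Describing a contour by an Euler tour, we find at most $Cj^24^j$ contours of length $j$. Hence

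$$|P_\lambda(S\triangle\{x\})-P_\lambda(S)|\le\Big[\exp\Big(2C\sum_{j\ge1}j^2(4\vartheta)^j\Big)-1\Big]P_\lambda(S).$$

Since $\ell$ was fixed independently of $\epsilon$, we can choose $\epsilon$ so that the bracket is at most $1/2$. This proves (23) for $\lambda=1$.

In particular $P_1(\emptyset)\le2P_1(\{x\})$. Since $2P_1(S)=P(S)+P(S\triangle\{y\})$ and $P(\{y\})\ge0$, inequality (15) follows. ∎

---

To return to the Green's function, consider

$$\Xi=\sum_{i\in x}R_{ii}+\sum_{i\in x,\ j\in y}(R_{ii}R_{jj}-R_{ij}R_{ji}),$$

where $i$ and $j$ run over orthonormal bases at $x$ and $y$. This sum of non-negative minors does not depend on the bases. It can only decrease if the indices are restricted to the ranges of $\Pi_x$ and $\Pi_y$.

Add $t\Pi_x+t'\Pi_y$ to the matrix in (12) and differentiate at $t=t'=0$. This shows that the conditional mean of the restricted sum is $\langle\partial_xZ+\partial_x\partial_yZ\rangle_q/P(\emptyset)$, where $\partial_x=\partial/\partial q_x$. For odd $k$ and $v\le2/\pi$,

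$$\langle kq^{k-1}\rangle=v^{-1}\langle|q|^{k+1}\rangle\ge v^{-1}\langle|q|\rangle\langle|q|^k\rangle\ge\langle|q|^k\rangle .$$

Comparing monomials, the numerator is at least $P(\{x\})+P(\{x,y\})$. By (15), for every function $\Phi\ge0$,

$$\langle\Xi\,\Phi(\psi)\rangle\ge\tfrac12\langle\Phi(\psi)\rangle .\tag{25}$$

The freedom in $\Phi$ allows us to suppress resonances. Take $\Phi=\exp[-(|\psi_x|^2+|\psi_y|^2)/2]$. Let $f$ be centered with independent components, of variance one at $x$ and $y$ and of variance decreasing to zero elsewhere. Let $r$ be the $2n\times2n$ block of $R$ on $\{x,y\}$. The average of $\Phi$ over $f$ increases to $1/\mathcal D$, where $\mathcal D=\det(1+rr^T)^{1/2}$.

By the Cauchy-Binet formula, $\mathcal D\ge1$ and $\mathcal D$ bounds every minor of $r$. Thus $\Xi/\mathcal D\le\min(\Xi,n+n^2)$. Put

$$\zeta={\rm Tr}\,R_{xx}+{\rm Tr}\,R_{yy}+\|R_{xy}\|+\|R_{yx}\| .$$

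For $\zeta\le1$ we have $\Xi\le2\zeta$. Monotone convergence in (25) therefore gives

$$(n+n^2)\,\langle\min(1,\zeta)\rangle\ge\tfrac12\langle1/\mathcal D\rangle .\tag{26}$$

We also need a bound on the antisymmetric parts of $R_{xx}$ and $R_{yy}$. For two indices $i\ne j$ at the same site, the corresponding $2\times2$ block of $R$ is almost surely the inverse of a Schur complement

$$\begin{pmatrix}a&b+u\\ b-u&a'\end{pmatrix},\qquad aa'\ge b^2 .$$

Here $u$ is the sum of $W^{ij}$ and a term independent of $W^{ij}$. The determinant is at least $u^2$, so $|R_{ij}-R_{ji}|\le2/|u|$. The conditional density of $u$ is at most $(2\pi v)^{-1/2}$. With probability at least $3/4$, both antisymmetric parts are therefore bounded by a constant depending only on $N$ and $g'$.

If ${\rm Prob}(\zeta\le1)\ge1/2$, it follows that $\|r\|$ is bounded by such a constant with probability at least $1/4$. Here we use that the symmetric parts are non-negative and bounded by their traces. The right side of (26) is then bounded below. In the opposite case $\langle\min(1,\zeta)\rangle\ge1/2$. In both cases

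$$\langle\min(1,\zeta)\rangle\ge c_N>0,\tag{27}$$

uniformly in $L\ge L_0$, $x\ne y$ and $0\le\omega\le\omega_0$.

For $\omega=0$ the matrix $R$ is antisymmetric and $\zeta=2\|G_L(0;x,y)\|$. This proves (7).

For fixed $\omega>0$ let $L\to\infty$ and $|x-y|\to\infty$. By the Combes-Thomas estimate $R_{xy}$ and $R_{yx}$ tend to zero, and each of the two traces converges in distribution to ${\rm Im\,Tr}\,G(i\omega;0,0)$. Hence $\langle\min(1,{\rm Im\,Tr}\,G(i\omega;0,0))\rangle\ge c_N/2$. This proves (8).

---

It remains to establish the plateaux. Let $M=\phi(\mu)\in K\cap\mathcal P$, and choose a new large $\ell$, independent of $N$.

In terms of Pauli matrices, $-iW_x=\frac12\sqrt{g'}\sum_{j=0}^3\sigma_j\otimes\xi_{x,j}$, with $\xi_{x,j}$ as in (II). Thus (II) applies to the full Hamiltonian on a periodic square $B$. The matrix $\mathcal S(\mathcal G)$ is block diagonal, with blocks $g\sigma_3\mathcal G_{xx}\sigma_3+\frac12g'\,{\rm Tr}_2\,\mathcal G_{xx}$.

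With $\mathcal L=\sum b_j\otimes a_j$ we have a factorization of the type used by Lehner [16]:

$$(1+\mathcal L^*H_\mu^{-1})H_\mu(1+H_\mu^{-1}\mathcal L)=H_{\mu+gF_\ell(\mu)}+\mathcal L+\mathcal L^*,\qquad\|H_\mu^{-1}\mathcal L\|_\infty^2=\|\mathcal S(H_\mu^{-2})\|_\infty=\bar gI_\ell(\mu).$$

Now $\bar gI_\ell\to\bar gI<1$ and $F_\ell\to F$. So there is $\Delta>0$ such that $H_M+\mathcal L+\mathcal L^*$ has no spectrum in $(-6\Delta,6\Delta)$ for all large $\ell$.

Call a square of side $2\ell+1$ *bad* if its periodic Hamiltonian has spectrum in $(-4\Delta,4\Delta)$. The distance of the spectrum from zero has Lipschitz constant $O(N^{-1/2})$ in the standard Gaussian variables. By (II) and concentration,

$${\rm Prob}(B\text{ is bad})\le e^{-cN}.\tag{28}$$

A finite net in the parameters makes (28) uniform for $M\in K\cap\mathcal P$. It is also uniform along the path $(g,g')\to\alpha^2(g,g')$, $0\le\alpha\le1$, taken at fixed $\mu$.

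Put $\varrho=N^2$, and suppose that no square meeting the ball $|x'-x|\le\varrho$ is bad. Take a partition of unity $\sum_a\chi_a^2=1$ by translates of a smooth function supported in the interior of a square. It satisfies $\sum_a|[H,\chi_a]u|^2\le C^2\ell^{-2}|u|^2$. For vectors $u$ supported in the ball and large $\ell$ it follows that

$$|Hu|\ge(4\Delta-C/\ell)|u|\ge3\Delta|u| .$$

Hence $|(H-z)u|\ge2\Delta|u|$ for $|{\rm Re}\,z|\le\Delta$.

Apply this to the columns of $G(z;\cdot,y)$ multiplied by $\varphi(x')=\max(e^{-a|x'-x|}-e^{-a\varrho},0)$. Nearest neighbor differences of $\varphi$ vanish outside the ball and are at most $Ca(\varphi+e^{-a\varrho})$ inside. For small fixed $a$, the part of the commutator $[H,\varphi]$ proportional to $\varphi$ can be absorbed. We obtain

$$\|G(z;x,y)\|\le C\sqrt n\,1_{|x-y|\le\varrho}+Ce^{-a\varrho}\sum_{|x'-x|\le\varrho}\|G(z;x',y)\|,\tag{29}$$

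with $a$ and $C$ independent of $N$.

Bad squares are handled by a reverse Hölder inequality for rational functions, an idea taken from Elgart, Shamis and Sodin [17]. By the finite rank resolvent formula, $\|G(z;x,y)\|^2=p_1/p_2$ as a function of the disorder in one square $B$. Here $p_1$ and $p_2$ are non-negative polynomials of degree at most $d=2n|B|$, and the case $p_1\equiv0$ is trivial.

Put $s=1/(4d)$ and $\Theta=\|G(z;x,y)\|^s$, and let $\langle\cdot\rangle_B$ be the average over the disorder in $B$. The Schwarz inequality and (9) give $\langle\Theta^2\rangle_B\langle\Theta^{-2}\rangle_B\le C_0$. Jensen's inequality then gives $\langle\Theta^2\rangle_B\le C_0\langle\Theta\rangle_B^2$. By (28),

$$\langle\Theta\,1_{B\text{ bad}}\rangle\le(C_0e^{-cN})^{1/2}\langle\Theta\rangle .$$

For large $N$, the $O(N^4)$ relevant squares together contribute at most $\langle\Theta\rangle/2$. With $m(x)=\langle\|G(z;x,y)\|^s\rangle$, inequality (29) yields

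$$m(x)\le C\,1_{|x-y|\le\varrho}+C\varrho^2e^{-as\varrho}\max_{|x'-x|\le\varrho}m(x').$$

Since $s\varrho$ is proportional to $N$, the last coefficient is at most $1/2$ for large $N$. The function $m$ is bounded because ${\rm Im}\,z\ne0$. Iteration proves (6).

By (6), zero is almost surely not an eigenvalue of $H$, and

$$P_F=\frac12-\frac1{2\pi}\int_0^\infty[G(i\omega)+G(-i\omega)]\,d\omega .$$

For $\omega\le1$ we use (6) together with $\|G\|\le\|G\|^s(\sqrt n/\omega)^{1-s}$ for the blocks of $G$. For $\omega>1$ we use the Combes-Thomas estimate. This shows that $\langle\|P_F(x,y)\|\rangle$ decays exponentially, uniformly in $\alpha$.

The blocks of $G(\pm i\omega)$ are continuous in $\alpha$, so by these bounds the blocks of $P_F$ are continuous in the mean. The Hall conductivity is therefore continuous in $\alpha$, and by (III) it is an integer. At $\alpha=0$ the Hamiltonian is $H_\mu\otimes1_N$, and the value is $N\sigma^0_{xy}(\mu)$. This completes the proof of the Theorem. ∎

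---

Some questions are left open. Part (b) concerns the Green's function and the local DOS at $E=0$. It gives neither the conductivities inside the interval nor a transport exponent of the kind obtained at a single point in Refs. [8,9]. The required size of $N$ is not computed, and small neighborhoods of $M_\pm$ are not resolved.

Part (b) also needs $g'>0$ and the particle-hole symmetry. It does not cover the complex Hermitean mass of Ref. [2], for which scaling theory predicts no metallic interval at finite $N$. Part (a) needs neither assumption, and it holds for that ensemble too by the unitary version of (II) [12].

In conclusion, the Hall transition of the Dirac fermions (2) splits at finite $N$. For arbitrarily weak disorder and sufficiently many levels, increasing $M$ takes the system from the plateau $\sigma_{xy}=N$, through an interval in which the Green's function does not decay, to the plateau $\sigma_{xy}=0$. The two changes take place in windows which shrink to the saddle point values $M_\pm$ as $N\to\infty$.

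---

**References**

[1] A.W.W. Ludwig, M.P.A. Fisher, R. Shankar and G. Grinstein, Phys. Rev. B **50**, 7526 (1994)

[2] K. Ziegler, *Integer Quantum Hall Effect for Lattice Fermions*, cond-mat/9408035

[3] K. Ziegler, Phys. Rev. B **55**, 10661 (1997); cond-mat/0004318

[4] M. Bocquet, D. Serban and M.R. Zirnbauer, Nucl. Phys. B **578**, 628 (2000)

[5] T. Senthil and M.P.A. Fisher, Phys. Rev. B **61**, 9690 (2000)

[6] N. Read and A.W.W. Ludwig, Phys. Rev. B **63**, 024404 (2000); J.T. Chalker, N. Read, V. Kagalovsky, B. Horovitz, Y. Avishai and A.W.W. Ludwig, Phys. Rev. B **65**, 012506 (2001)

[7] M.V. Medvedyeva, J. Tworzydło and C.W.J. Beenakker, Phys. Rev. B **81**, 214203 (2010)

[8] F. Germinet, A. Klein and J.H. Schenker, Ann. Math. **166**, 215 (2007)

[9] G. Panati, C. Rojas-Molina and V. Rossi, arXiv:2604.27194

[10] X. Lai and F. Yang, arXiv:2609.24426

[11] A. Carbery and J. Wright, Math. Res. Lett. **8**, 233 (2001)

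[12] H. Schultz, Probab. Theory Relat. Fields **131**, 261 (2005); U. Haagerup and S. Thorbjørnsen, Ann. Math. **162**, 711 (2005)

[13] J.W. Helton, R. Rashidi Far and R. Speicher, Int. Math. Res. Not. **2007**, rnm086

[14] J. Bellissard, A. van Elst and H. Schulz-Baldes, J. Math. Phys. **35**, 5373 (1994); M. Aizenman and G.M. Graf, J. Phys. A **31**, 6783 (1998)

[15] C. Kopper, J. Magnen and V. Rivasseau, Commun. Math. Phys. **169**, 121 (1995)

[16] F. Lehner, Amer. J. Math. **121**, 453 (1999)

[17] A. Elgart, M. Shamis and S. Sodin, J. Eur. Math. Soc. **16**, 909 (2014)
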